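\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\usepackage[lmargin=30mm,rmargin=30mm,tmargin=25mm,bmargin=25mm]{geometry}
\renewcommand{\baselinestretch}{1.1}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\ga}{ga}
\DeclareMathOperator{\qn}{qn}
\DeclareMathOperator{\sg}{sg}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{\bf Geometric antithickness is not bounded\\ by book thickness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph drawn in the plane with straight edges. The disjointness graph of the drawing has vertex set $E(G)$, with two edges adjacent if they do not meet. The least chromatic number of this graph, over all drawings of $G$, is the geometric antithickness of $G$. Dujmovi\'c and Wood~[2018] conjectured that this parameter is tied to geometric thickness. We disprove their conjecture in a strong form: there are $n$-vertex graphs of bounded degree and bounded book thickness in which every straight-line drawing has
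$$n^{\Omega(1/(\log\log n)^2)}$$
pairwise disjoint edges.
\end{abstract}

\section{Introduction}

A \emph{geometric drawing} of a graph $G$ places the vertices at distinct points of the plane, and draws each edge as a line segment that contains no other vertex. The drawing is \emph{convex} if the vertices are in convex position. Its \emph{disjointness graph} has vertex set $E(G)$, with two edges adjacent if they are disjoint. Independent sets in this graph are called \emph{thrackles}. The \emph{geometric antithickness} $\ga(G)$ is the least chromatic number of the disjointness graph of a geometric drawing of $G$. Allowing only convex drawings gives the \emph{convex antithickness}. If crossing edges, rather than disjoint edges, must get distinct colours, then the corresponding parameters are the \emph{geometric thickness} and the \emph{book thickness} (or \emph{stack-number}).

Disjointness graphs of complete geometric graphs were introduced by Araujo, Dumitrescu, Hurtado, Noy and Urrutia~\cite{ADHNU}. Fabila-Monroy, Jonsson, Valtr and Wood~\cite{FJVW} showed that $K_n$ has convex antithickness
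$$n-\left\lfloor\sqrt{2n+\tfrac14}-\tfrac12\right\rfloor.$$
General graphs were studied by Dujmovi\'c and Wood~\cite{DW18}. Call two parameters \emph{tied} if each is bounded by a function of the other. Their two main conjectures were that geometric thickness is tied to geometric antithickness, and that book thickness is tied to convex antithickness. Dujmovi\'c, Eppstein, Hickingbotham, Morin and Wood~\cite{DEHMW} refuted the second conjecture, by finding graphs with bounded convex antithickness and unbounded book thickness. In the opposite direction, graphs with book thickness at most $2$ have bounded convex antithickness~\cite{DW18,DJMMUW}.

We disprove the first conjecture. In fact, even the larger of the two thickness parameters does not bound the smaller of the two antithickness parameters, and the gap is nearly polynomial. Below, $c$ denotes a positive absolute constant.

\begin{theorem}
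\label{main}
For all large $n$, there is an $n$-vertex graph $G$ with maximum degree at most $35$ and book thickness at most $32$, such that
$$\ga(G)\geq n^{c/(\log\log n)^2}.$$
\end{theorem}

Pach and T\"or\H{o}csik~\cite{PT} proved that if no $k+1$ of a set of segments in the plane are pairwise disjoint, then their disjointness graph is $k^4$-colourable. Hence, with a smaller $c$, every geometric drawing of $G$ has $n^{c/(\log\log n)^2}$ pairwise disjoint edges.

For geometric thickness there is also an explicit example with a polynomial gap. Let $G\boxtimes K_9$ be obtained from $G$ by replacing each vertex by a $K_9$ and each edge by a $K_{9,9}$. Let $K'_{n,n}$ be obtained from $K_{n,n}$ by subdividing each edge once.

\begin{theorem}
\label{explicit}
$K'_{n,n}\boxtimes K_9$ has geometric thickness at most $23$ and geometric antithickness at least $cn^{1/46}$.
\end{theorem}

The proof of Theorem~\ref{main} passes through queue layouts. Given a linear order $\prec$ of $V(G)$, a \emph{queue} is a set of edges containing no two edges $uv$ and $xy$ with $u\prec x\prec y\prec v$. The \emph{queue-number} $\qn(G)$ is the least number of queues that cover $E(G)$, over all orders. It is tied to convex antithickness~\cite{DW18}. We prove the following estimate along the way.

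\begin{theorem}
\label{queue}
For all large $n$, there is an $n$-vertex graph with maximum degree at most $3$, book thickness at most $3$, and queue-number at least $n^{c/(\log\log n)^2}$.
\end{theorem}

In particular, the question of Heath, Leighton and Rosenberg~\cite{HLR} whether queue-number is bounded by stack-number, left open in~\cite{DEHMW,KKPU}, has a negative answer. However, a lower bound for convex position says nothing by itself about other point sets. For example, subdivided complete graphs have unbounded convex antithickness but geometric antithickness $2$~\cite{DW18}.

The proof of the lower bound in Theorem~\ref{main} has two parts. In Section~\ref{Reduction} we show that blowing up vertices into cliques removes the advantage of non-convex drawings. This proves Theorem~\ref{explicit}, and reduces Theorem~\ref{main} to a statement about queues. In Section~\ref{LowerBound} we perturb reflections of a cycle randomly at every scale, and show that no linear order makes the resulting maps close to increasing. The graph and its book embedding are described in Section~\ref{UpperBound}. We do not know whether geometric thickness is bounded by geometric antithickness, or whether the bound in Theorem~\ref{main} can be made polynomial.

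\section{Reduction to Queue Layouts}
\label{Reduction}

Let $\prec$ be a linear order on a set. A set of ordered pairs is a \emph{rising chain} if it contains no $(u,v)$ and $(u',v')$ with $u\prec u'$ and $v\succ v'$. It is a \emph{falling chain} if it contains no $(u,v)$ and $(u',v')$ with $u\prec u'$ and $v\prec v'$. A queue becomes a rising chain when its edges are all oriented forwards, or all backwards. Conversely, the forward edges and the backward edges of a rising chain form two queues.

A \emph{$q$-chain layout} of a graph consists of an order of the vertices, an orientation of the edges, and a partition of the oriented edges into at most $q$ chains, each designated as rising or falling. This is close to the separated mixed layouts of Katheder, Kaufmann, Pupyrev and Ueckerdt~\cite{KKPU}.

Small perturbations of a geometric drawing destroy no crossing. So we assume that no three vertices are collinear and no two lie on a vertical line. For vectors $y,z\in\mathbb{R}^2$, let $\sg(y,z)$ be the sign of $\det(y,z)$. If segments $ab$ and $a'b'$ cross, then $a'$ and $b'$ lie on opposite sides of the line $ab$, and therefore
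\begin{equation}
\label{turn}
\sg(b-a,\,b'-a')=\sg(a'-a,\,b-a).
\end{equation}
The next lemma says that if each side and diagonal of a convex pentagon crosses its counterpart in a second pentagon, then all the diagonals turn the same way.

\begin{lemma}
\label{pentagon}
Let $p_1,\dots,p_5$ be the vertices of a convex pentagon in cyclic order. Let $p'_1,\dots,p'_5$ be points such that $p_ip_j$ crosses $p'_ip'_j$ whenever $i\neq j$. Then $\sigma_{ij}:=\sg(p_j-p_i,\,p'_j-p'_i)$ takes the same value on all five diagonals $p_ip_j$.
\end{lemma}

\begin{proof}
Take indices modulo $5$, and note that $\sigma_{ij}=\sigma_{ji}$. By~\eqref{turn}, $\sigma_{ij}$ records the side of the line $p_ip'_i$ that contains $p_j$. By convexity, the sequence $\sigma_{i,i+1},\dots,\sigma_{i,i+4}$ changes sign at most once. Call this sequence \emph{row $i$}.

It suffices to show that the two diagonals at each vertex have the same sign. Suppose that $\sigma_{13}=s$ and $\sigma_{14}=-s$. By symmetry we may assume that $\sigma_{34}=-s$. Row $1$ gives $\sigma_{12}=s$, and row $3$ gives $\sigma_{32}=s$. So row $2$ starts and ends with $s$, implying $\sigma_{24}=s$. Now $(\sigma_{41},\sigma_{42},\sigma_{43})=(-s,s,-s)$, and row $4$ changes sign twice, which is a contradiction.
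\end{proof}

The following lemma is the geometric core of the paper. The halving line in its proof plays the role of the common edge of two maximal convex thrackles in~\cite[Lemma~2]{FJVW}.

\begin{lemma}
\label{rigid}
If $\ga(G\boxtimes K_9)\leq k$, then $G$ has a $450k^{23}$-chain layout.
\end{lemma}

\begin{proof}
Fix a drawing of $G\boxtimes K_9$ whose edges are $k$-coloured so that each colour class is a thrackle. Any nine points in general position include five in convex position~\cite{KKS}. For each $u\in V(G)$, choose five copies of $u$ in convex position. Name them $u_1,\dots,u_5$ in clockwise order, with $u_1$ leftmost.

The projections to the $x$-axis of the edges of one colour pairwise intersect, so some vertical line meets all these edges. Choose one such line for each colour. These lines, and the components of their complement, partition the plane into at most $2k+1$ zones. If $uv\in E(G)$, then $u_1v_1$ meets one of the lines, so $u_1$ and $v_1$ lie in different zones. The \emph{type} of $u$ consists of the zone containing $u_1$ and the colours of the ten edges $u_iu_j$. There are at most $3k^{11}$ types, and adjacent vertices have different types.

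Let $u$ and $u'$ be distinct vertices of the same type. Then $u_iu_j$ crosses $u'_iu'_j$ for all $i\neq j$. Let $\sigma(u,u')$ be the common sign of the diagonals, given by Lemma~\ref{pentagon}. Order $V(G)$ first by type and then by the slope of $u_1u_3$. Thus $u\prec u'$ if and only if $\sigma(u,u')=+1$.

Orient $G$ arbitrarily, and consider an edge $(u,v)$.We claim that some line passes through a point $u_i$ and a point $v_j$, and has two vertices of each pentagon on each side. To see this, take the median line of each pentagon in a given direction. Rotating the direction by $\pi$ exchanges the order of these two lines, so they coincide at some moment. General position gives the claim.

This line separates $u_{i+1},u_{i+2}$ from $u_{i+3},u_{i+4}$. So for some $\alpha\in\{\pm1\}$, the vector $\alpha(v_j-u_i)$ is a positive combination of the diagonals $u_{i+2}-u_i$ and $u_{i+3}-u_i$. Likewise, for some $\beta\in\{\pm1\}$, the vector $\beta(u_i-v_j)$ is a positive combination of the diagonals at $v_j$. The \emph{type} of $(u,v)$ consists of the types of $u$ and $v$, the indices $i$ and $j$, the sign $\alpha\beta$, and the colour of $u_iv_j$. There are at most $450k^{23}$ edge types.

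Let $(u,v)$ and $(u',v')$ have the same type, where $u\neq u'$ and $v\neq v'$. Since adjacent vertices have different types, these four vertices are distinct. So $u_iv_j$ crosses $u'_iv'_j$. Applying~\eqref{turn} at both ends of this pair of segments, and to the diagonals at $u_i$ and $v_j$, we get
$$\alpha\,\sigma(u,u')=\sg(u'_i-u_i,\,v_j-u_i)=\sg(v'_j-v_j,\,u_i-v_j)=\beta\,\sigma(v,v').$$
Hence the edges of this type form a rising chain if $\alpha\beta=+1$, and a falling chain otherwise.
\end{proof}

Blowing up has little effect on thickness. A \emph{star forest} is a graph in which every component is a star.

\begin{lemma}
\label{blowup}
If some geometric drawing of $G$ is the union of $s$ noncrossing star forests, then $G\boxtimes K_9$ has geometric thickness at most $9s+5$. If the drawing is convex, then $G\boxtimes K_9$ has book thickness at most $9s+5$.
\end{lemma}

\begin{proof}
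Replace each vertex by nine nearby points in convex position. In the convex case, keep all the points on one circle. For each star forest and each $a\in[1,9]$, give one colour to the edges that join the $a$-th copy of the centre of a star to the copies of its leaves. These edges do not cross. Five further colours suffice for the cliques, since $K_9$ has book thickness $5$~\cite{BK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Let $w_{ij}$ be the vertex of $K'_{n,n}$ that subdivides the edge $a_ib_j$. Place $w_{ij}$ at $(i,j)$, place $a_i$ at $(i-\frac12,-1)$, and place $b_j$ at $(-1,j-\frac12)$. After a small perturbation, the stars at the $a_i$ and the stars at the $b_j$ form two noncrossing star forests. So the upper bound follows from Lemma~\ref{blowup}.

Now consider a $q$-chain layout of $K'_{n,n}$. Group the $w_{ij}$ according to the chains and orientations of their two edges. There are at most $4q^2$ groups. As we run through one group in order, $a_i$ and $b_j$ both move monotonically, and at each step at least one of them moves. So a group has fewer than $2n$ members, and $8q^2\geq n$. The lower bound follows from Lemma~\ref{rigid}.
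\end{proof}

It remains to eliminate the falling chains, which we do by taking disjoint copies.

\begin{theorem}
\label{reduction}
Let $H$ be a graph whose cycle space is spanned by cycles of length at most $\lambda$, and let $M>|E(H)|\,(900k^{23})^{\lambda}$. If the disjoint union of $M$ copies of $H\boxtimes K_9$ has geometric antithickness at most $k$, then $\qn(H)\leq 1800k^{23}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{rigid}, the disjoint union of $M$ copies of $H$ has a $q$-chain layout, where $q:=450k^{23}$. Give an edge $e$ the sign $\varepsilon(e)=+1$ if its chain is rising, and $\varepsilon(e)=-1$ otherwise. Call a cycle \emph{balanced} if the product of its signs is $+1$.

Let $C$ be a cycle of $H$ of length at most $\lambda$. Suppose that in two copies of $C$, corresponding edges have the same chain and the same orientation. For $x\in V(C)$, let $o(x):=+1$ if the first copy of $x$ precedes the second, and let $o(x):=-1$ otherwise. Then $\varepsilon(xy)=o(x)o(y)$ for each edge $xy$ of $C$, so both copies are balanced. Hence at most $(2q)^\lambda$ copies of $C$ are unbalanced.

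Apply this to a basis of the cycle space, which has at most $|E(H)|$ members. We obtain a copy of $H$ in which every cycle is balanced. Its vertices split into two sets $V_1$ and $V_2$ such that the negative edges are exactly those between $V_1$ and $V_2$. Put $V_1$ before $V_2$, keep the order on $V_1$, and reverse the order on $V_2$. Split each chain in two, according to which set contains the tail of the edge. Each part is now a rising chain. Thus $\qn(H)\leq4q$.
\end{proof}

\section{Proof of Lower Bound}
\label{LowerBound}

Let $h$ be a large integer, and let
$$b:=h^4,\qquad N:=b^h,\qquad \Delta:=b^7.$$
All implied constants are absolute. Let $V:=\{0,1,\dots,N-1\}$, which we identify with $\Z_N$. For $0\leq j\leq h$, a \emph{$j$-cell} is an interval $[ab^j,(a+1)b^j)\subseteq V$ with $a\in\Z$. We also regard $V$ as the only $(h+1)$-cell. Let $[x]_j$ be the $j$-cell containing $x$. A point of $V$ is \emph{good} if its $h$ digits in base $b$ are all nonzero. The proportion of points that are not good is at most $h/b$.

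We use Hoeffding's inequality~\cite{Hoeffding}: the mean of $\mu$ independent random variables with values in $[0,1]$ differs from its expectation by more than $\epsilon$ with probability at most $2e^{-2\epsilon^2\mu}$. Fix a multiset $T$ of $b$ elements of $\Z_N$ on which every nontrivial character has average at most $1/h$ in absolute value. As in Alon and Roichman~\cite{AR}, a random choice works, since it fails with probability at most $4Ne^{-h^2/8}<1$.

For each $i\in[1,\Delta]$, each $j\in[0,h-1]$ and each $(j+2)$-cell $u$, we will choose a digit $\xi(i,j,u)\in[0,b-1]$, said to have \emph{level} $j$. For $t\in T$ and $0\leq m\leq h$, let
$$c_{i,m}(x):=\sum_{j=m}^{h-1}\xi(i,j,[x]_{j+2})\,b^j
\qquad\text{and}\qquad
s_{t,i,m}(x):=t+c_{i,m}(x)-x \pmod N.$$
For $m<h$, the function $c_{i,m}$ is constant on $(m+2)$-cells. So $s_{t,i,0}$ is a reflection of $\Z_N$ that has been perturbed at every scale. This is in the spirit of the iterated lifts of Bilu and Linial~\cite{BL}.

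\begin{lemma}
\label{decreasing}
The integer-valued function $x\mapsto c_{i,m}(x)-x$ is strictly decreasing on the good points.
\end{lemma}

\begin{proof}
Let $x<x'$ be good. If $[x]_2=[x']_2$, then $c_{i,m}(x)=c_{i,m}(x')$. Otherwise, let $j$ be maximal with $[x]_{j+2}\neq[x']_{j+2}$. The digits of level greater than $j$ agree, so $c_{i,m}(x')-c_{i,m}(x)<b^{j+1}$. Since $x'$ is good, it lies at least $b^{j+1}$ beyond the left end of $[x']_{j+2}$. So $x'-x>b^{j+1}$.
\end{proof}

The aim of this section is to prove the following result.

\begin{theorem}
\label{chains}
There is a constant $c_0>0$ such that, for all large $h$, the digits can be chosen as follows. For every linear order $\prec$ on $V$, there are $t$ and $i$ such that the pairs $(x,s_{t,i,0}(x))$ with $x$ good cannot be covered by fewer than $2^{c_0h}$ rising chains.
\end{theorem}

The idea is to subdivide $V$ alternately by $\prec$ and by cells. At about half of the scales, we show that a constant proportion of the pairs see the number of available chains halve.

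Once the digits are fixed, let $t\in T$, $i\in[1,\Delta]$, $X\in V$ and $U_m\in[0,b^m-1]$ be independent and uniformly random, and let
$$Y_m:=s_{t,i,m}(X)+U_m\pmod N.$$
Thus $Y_0=s_{t,i,0}(X)$, and $Y_m$ is obtained from $Y_0$ by replacing the digits of level less than $m$ by fresh random digits. We first show that a test with a short description cannot distinguish $Y_m$ from $Y_{m+1}$.

\begin{lemma}
\label{digits}
The digits can be chosen so that the following holds whenever $0\leq m\leq J-3$ and $J\leq h$. Let $r:=J-2-m$ and $\ell:=\max\{m-1,0\}$. Let $f_a,f'_a:V\to[0,1]$ be constant on $\ell$-cells, where $a$ ranges over a set of size $2h^r$, and assume that $\sum_af_a\leq1$ and $\sum_af'_a\leq1$. Let $\tau$ be any $\{0,1\}$-valued function, and put
$$S(Y):=\E\sum_{a,a'}\tau(t,i,[X]_J,[Y]_J,a,a')\,f_a(X)f'_{a'}(Y).$$
Then $|S(Y_m)-S(Y_{m+1})|\leq3h^{-r}+b^{-1}$.
\end{lemma}

\begin{proof}
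Choose the digits independently and uniformly at random. We prove the inequality for each fixed value of $t$. Fix $m$ and $J$, and condition on the digits of level greater than $m$. This determines $S(Y_{m+1})$.

For fixed $f$, $f'$ and $\tau$, the quantity $S(Y_m)$ is the mean of $\mu:=\Delta N/b^{m+2}$ terms in $[0,1]$, one for each $i$ and each $(m+2)$-cell $u$. Each term depends only on its own digit $\xi(i,m,u)$. The expectation of $S(Y_m)$ is $S(Y_{m+1})$, since $\xi b^m+U_m$ is distributed as $U_{m+1}$ when $\xi$ is a uniform digit. So the inequality fails with probability at most
$$2\exp(-18\mu h^{-2r}-2\mu b^{-2}).$$

We now count the choices. Since $S$ is linear in $f$ and in $f'$, it suffices to treat $\{0,1\}$-valued functions. There are at most $\mu b^{-4}$ $\ell$-cells, and $\ln(2h^r+1)\leq b$. So there are at most $\exp(2\mu b^{-3})$ choices for $(f,f')$.

Given $i$ and $v=[X]_J$, both $Y_m$ and $Y_{m+1}$ lie in $t+c_{i,J-2}(v)-v+[0,b^{J-2})$. This cyclic interval is determined by the conditioning, and it meets at most three $J$-cells. So at most
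$$3\Delta Nb^{-J}(2h^r)^2=12\mu h^{-2r}$$
values of $\tau$ matter. Taking a union bound over $f$, $f'$ and these values, the failure probability is at most $2\exp(-\mu b^{-2})\leq2\exp(-b^5)$. Finally, there are at most $bh^2$ triples $(t,m,J)$.
\end{proof}

Fix such a choice of digits, and let $B:=2e^{40}$. For $3\leq J\leq h$, a \emph{$J$-system} is a partition $\RR$ of $V$ into \emph{classes}, each contained in a $J$-cell, together with disjoint subsets $R^0,R^1$ of each class $R$, such that
\begin{equation}
\label{spread}
\frac{|(R^0\cup R^1)\cap u|}{b^m}\leq B^{J-m}\,\frac{|R|}{b^J}
\qquad\text{for every $m\in[0,J]$ and every $m$-cell $u$.}
\end{equation}
Its \emph{balance} is
$$\kappa:=\frac1N\sum_{R\in\RR}\frac{|R^0|\,|R^1|}{|R|}.$$
A \emph{selector} assigns a value $\theta=\theta(t,i,R,R')\in\{0,1\}$ to each $t$, each $i$, and each ordered pair of classes. For the next two lemmas, fix a $J$-system and a selector. Let
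$$\Gamma(Y):=\Pr\big[X\in R^{\theta}\text{ and }Y\in (R')^{1-\theta}\big],$$
where $R$ and $R'$ are the classes containing $X$ and $Y$ respectively.

We rewrite $\Gamma$ by sampling classes. A \emph{sample} picks one class $R_v\subseteq v$ in each $J$-cell $v$, where $R$ is picked with probability $|R|/b^J$. Given $\ell\leq J$, a sample defines two functions
$$g^\eta(x):=\frac{|R_v^\eta\cap[x]_\ell|/b^\ell}{|R_v|/b^J},\qquad\text{where $v=[x]_J$ and $\eta\in\{0,1\}$.}$$
These are constant on $\ell$-cells. By~\eqref{spread}, $g^0+g^1\leq B^{J-\ell}$. For each $x$, the expectation of $g^0(x)+g^1(x)$ is at most $1$.

Let a second, independent sample $(R'_v)$ define $\tilde g^0$ and $\tilde g^1$. We claim that if $m\leq J-2$, and either $\ell<m$ or $\ell=0$, then
\begin{equation}
\label{sample}
\big|\Gamma(Y_m)-\E\,g^\theta(X)\,\tilde g^{1-\theta}(Y_m)\big|\leq 4/b,
\end{equation}
where $\theta$ is evaluated at the sampled classes in $[X]_J$ and $[Y_m]_J$, and the expectation includes the samples. Indeed, this expectation is exactly the value of $\Gamma$ after $X$ and $Y_m$ are replaced by independent uniform points of $[X]_\ell$ and $[Y_m]_\ell$. If $\ell=0$, then this changes nothing. Otherwise, given $t$ and $i$, the distribution of $(X,Y_m)$ is already constant on $[X]_\ell\times[Y_m]_\ell$ whenever $2b^\ell\leq U_m<b^m-2b^\ell$. This fails with probability at most $4/b$, which proves~\eqref{sample}.

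\begin{lemma}
\label{hybrid}
$|\Gamma(Y_0)-\Gamma(Y_{J-2})|=O(1/h)$.
\end{lemma}

\begin{proof}
Let $0\leq m\leq J-3$. Define $r$ and $\ell$ as in Lemma~\ref{digits}, so that $J-\ell\leq r+3$, and let $L:=h^r$. Take $2L$ independent samples, giving functions $g_a^\eta$ and $\tilde g_a^\eta$ for $a\in[1,L]$. Let
$$F:=\frac1L\sum_a(g_a^0+g_a^1),$$
and define $\tilde F$ similarly. For each $x$, the random variable $F(x)$ has mean at most $1$ and variance at most $B^{r+3}/L$. When $F(x)>2$, we have $F(x)\leq2(F(x)-\E F(x))^2$. So
\begin{equation}
\label{tail}
\E\,F(x)\one_{F(x)>2}\leq2B^{r+3}/L,
\end{equation}
and the same holds for $\tilde F$.

Apply Lemma~\ref{digits} to the functions
$$f_{(a,\eta)}:=\frac{g_a^\eta\,\one_{F\leq2}}{2L}\qquad\text{and}\qquad f'_{(a',\eta')}:=\frac{\tilde g_{a'}^{\eta'}\,\one_{\tilde F\leq2}}{2L}.$$
Here we take $\tau=1$ exactly when $\eta=1-\eta'=\theta$, where $\theta$ is evaluated at the classes picked in the two given $J$-cells by samples $a$ and $a'$. Without the indicator functions, the average of $4S(Y)$ over the samples would be the expectation in~\eqref{sample}. By~\eqref{tail} and the independence of $F$ and $\tilde F$, the indicators change this average by at most $4B^{r+3}/L$. This applies to both $Y=Y_m$ and $Y=Y_{m+1}$. Hence
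$$|\Gamma(Y_m)-\Gamma(Y_{m+1})|\leq(8B^{r+3}+12)h^{-r}+12/b.$$
Summing over $m$, that is, over $r\in[1,J-2]$, gives the result.
\end{proof}

The next lemma is where the reflections matter. They reverse differences, and this produces a sum of squares.

\begin{lemma}
\label{square}
$\Gamma(Y_{J-2})\geq\kappa^2/(3B^6)-O(1/h)$.
\end{lemma}

\begin{proof}
Write $Y=Y_{J-2}$, $U=U_{J-2}$ and $w=b^J$. Use~\eqref{sample} with $\ell=J-3$, so that all the sampled functions are at most $B^3$. Fix the two samples for now. For $J$-cells $v,v'$ and $\eta\in\{0,1\}$, let
$$P_\eta:=\E\big[g^\eta(X)\,\tilde g^{1-\eta}(Y)\,\one_{Y\in v'}\ \big|\ t,\ i,\ X\in v\big]\leq B^6.$$
Whatever the value of $\theta$, we have $P_\theta\geq P_0P_1/B^6$. Thus $\E\,g^\theta(X)\tilde g^{1-\theta}(Y)\geq Q/B^6$, where
$$Q:=\E_{t,i,v}\sum_{v'}P_0P_1=\E\big[g^0(X)g^1(X^*)\,\tilde g^0(Y^*)\tilde g^1(Y)\,\one_{[Y]_J=[Y^*]_J}\big].$$
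Here $(X^*,U^*,Y^*)$ is a copy of $(X,U,Y)$ that is conditionally independent of it, given $t$, $i$ and $[X]_J$.

For an integer $D$, let $\phi_D(x):=g^0(x)g^1(x+D)$ if $x+D\in[x]_J$, and let $\phi_D(x):=0$ otherwise. Let $p(D)$ be the average of $\phi_D$ over $V$. Define $\tilde\phi_D$ and $\tilde p(D)$ in the same way from the second sample. The function $c_{i,J-2}$ is constant on $J$-cells. So if $X^*=X+D$, then $Y\equiv Y^*+D+U-U^*\pmod N$. Hence
$$Q\geq\frac1w\sum_{|D|<w}\E\big[\phi_D(X)\;\tilde\phi_{D+U-U^*}\big(t+c_{i,J-2}(X)-X-D+U^*\big)\big].$$

We now average over $t$. Fix $i$, $D$, $U$ and $U^*$, put $D':=D+U-U^*$, and let
$$e(z):=\E_t\,\tilde\phi_{D'}(t+z)-\tilde p(D').$$
Then $|e|\leq B^6$. By the choice of $T$ and Parseval's identity, the average of $|e|$ over $\Z_N$ is at most $B^6/h$. By Lemma~\ref{decreasing}, the function $c_{i,J-2}(x)-x$ takes each residue modulo $N$ at no more than two good points. So replacing the second factor above by $\tilde p(D')$ changes each expectation by $O(1/h+h/b)$. Thus
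$$Q\geq\frac1w\sum_D\E\,p(D)\,\tilde p(D+U-U^*)-O(1/h).$$

Finally, average over the two independent samples. Let $\bar p(D)$ be the common mean of $p(D)$ and $\tilde p(D)$. The sum of $g^\eta$ over a $J$-cell $v$ is $w|R_v^\eta|/|R_v|$, which implies that $\sum_D\bar p(D)=w\kappa$. Substituting $D=j-U$, and using the Cauchy--Schwarz inequality, we get
$$\sum_D\E\,\bar p(D)\,\bar p(D+U-U^*)=\sum_j\big(\E\,\bar p(j-U)\big)^2\geq\frac{(w\kappa)^2}{3w},$$
since at most $3w$ values of $j$ contribute. So the mean of $Q$ is at least $\kappa^2/3-O(1/h)$.
\end{proof}

We now produce systems from an arbitrary linear order $\prec$ on $V$. For $R\subseteq V$, let $R^-$ consist of the first $\lfloor|R|/2\rfloor$ elements of $R$ under $\prec$, and let $R^+:=R\setminus R^-$. Let $\RR_h:=\{V\}$. Given $\RR_j$, let $\RR_{j-1}$ consist of the nonempty intersections of $(j-1)$-cells with the sets $R^-$ and $R^+$, where $R\in\RR_j$. Let $R_j(x)$ be the class of $\RR_j$ containing $x$.

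\begin{lemma}
\label{tame}
For at least $h/2-2$ values of $J\in[3,h]$, there are sets $R^0\subseteq R^-$ and $R^1\subseteq R^+$ that make $\RR_J$ a $J$-system with balance at least $\frac1{10}$.
\end{lemma}

\begin{proof}
Let $\delta_j(x):=|R_j(x)|/b^j$, so that $\delta_0=\delta_h=1$. Say that $x$ is \emph{tame} at $J$ if $\delta_m(x)\leq e^{40(J-m)}\delta_J(x)$ for all $m\leq J$. Otherwise $x$ is \emph{wild} at $J$. For $R\in\RR_J$, let $R^0$ and $R^1$ be the sets of points of $R^-$ and $R^+$ that are tame at $J$. If $u$ is an $m$-cell, then $R\cap u$ is the union of at most $2^{J-m}$ classes of $\RR_m$. Each of these classes that contains a tame point has size at most $b^me^{40(J-m)}|R|/b^J$. So~\eqref{spread} holds.

To count wild points, let $d_j:=\ln(\delta_{j-1}/\delta_j)$, and let $d_j^+$ and $d_j^-$ be its positive and negative parts. Each class of $\RR_j$ splits into at most $2b$ classes of $\RR_{j-1}$. So $\Pr[d_j(X)<-s]\leq2e^{-s}$ for $s\geq0$, implying $\E\,d_j^-(X)\leq2$. Since $\sum_jd_j=0$, we get $\E\sum_jd_j^+(X)\leq2h$.

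We now use the usual covering argument for the maximal inequality. If $x$ is wild at $J$, then $d_{m+1}(x)+\dots+d_J(x)>40(J-m)$ for some $m<J$. Take such an interval $[m+1,J]$ for the largest $J$ at which $x$ is wild. Then do the same for the largest such $J$ not yet covered, and so on. These intervals are disjoint. Hence $x$ is wild at no more than $\frac1{40}\sum_jd_j^+(x)$ values of $J$, and the average of this bound over $x$ is at most $h/20$. So for at least $h/2$ values of $J\in[1,h]$, the proportion of wild points is at most $\frac1{10}$.

Fix such a $J\geq3$. If $R\in\RR_J$ contains a tame point, then taking $m=0$ shows that $|R|\geq(b/e^{40})^J\geq2$, and so $|R^-||R^+|\geq\frac29|R|^2$. Therefore every class $R$, with say $z$ wild points, satisfies $|R^0||R^1|/|R|\geq\frac29|R|-z$. Summing gives $\kappa\geq\frac29-\frac1{10}>\frac1{10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chains}]
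Suppose that, for each $t$ and $i$, the pairs $(x,s_{t,i,0}(x))$ with $x$ good are coloured with at most $q$ colours, so that each colour class is a rising chain under $\prec$. Fix $t$ and $i$, and let $R,R'\in\RR_J$. No colour appears in both $R^-\times(R')^+$ and $R^+\times(R')^-$. So one of these two boxes has at most half as many colours as $R\times R'$. Let $\theta(t,i,R,R'):=0$ if the first box has this property, and let $\theta(t,i,R,R'):=1$ otherwise.

For good $X$, let $q_J$ be the number of colours in $R_J(X)\times R_J(Y_0)$. Then
$$q\geq q_h\geq q_{h-1}\geq\dots\geq q_0\geq1.$$
Let $J$ be one of the values given by Lemma~\ref{tame}. If $X$ is good and the event defining $\Gamma(Y_0)$ occurs, then $q_{J-1}\leq q_J/2$. By Lemmas~\ref{hybrid} and~\ref{square}, this happens with probability at least $1/(300B^6)-O(1/h)$. For each outcome, it happens for at most $\log_2q$ values of $J$. Hence
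$$\log_2q\geq\Big(\frac h2-2\Big)\Big(\frac1{300B^6}-O(1/h)\Big),$$
and the theorem follows.
\end{proof}

\section{Proof of Upper Bound}
\label{UpperBound}

We now encode the maps $s_{t,i,0}$ in a subcubic graph $H$ with book thickness at most $3$. Routing edges through a binary tree, and transferring queue layouts along the resulting paths, are ideas of Dujmovi\'c and Wood~\cite{DW05}.

First we add some maps, whose only purpose is to create short cycles for Theorem~\ref{reduction}. Let $A$ consist of the numbers $ab^j$ with $0\leq a<b$ and $0\leq j<h$, the elements of $T$, and all numbers obtained from an element of $T$ by replacing its last few digits by $0$. Then $|A|\leq2bh$, and each element of $A\setminus\{0,1\}$ is the sum of two smaller elements of $A$. Let $\rho_a(x):=a-x\pmod N$.

Form a list of maps as follows. First come the $\rho_a$ with $a\in A$, in increasing order of $a$. Then come the $s_{t,i,m}$ with $m<h$, restricted to the good points, in decreasing order of $m$. We have $s_{t,i,h}=\rho_t$, and
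\begin{equation}
\label{relations}
\rho_{a+a'}=\rho_a\circ\rho_0\circ\rho_{a'},\qquad
s_{t,i,m}(x)=\rho_{\xi b^m}\big(\rho_0(s_{t,i,m+1}(x))\big),
\end{equation}
where $\xi=\xi(i,m,[x]_{m+2})$. So each value of a listed map, other than $\rho_0$ and $\rho_1$, is obtained by applying three earlier maps.

By Lemma~\ref{decreasing}, each listed map is the reduction modulo $N$ of a strictly decreasing function with values in $(-N,2N)$. Split its domain according to which multiple of $N$ is subtracted. This gives at most three strictly decreasing partial maps from $V$ to $V$, called \emph{pieces}. There are at most $h^{34}$ pieces in total.

Let $Z$ be the complete binary tree of depth $d:=\lceil34\log_2h\rceil$, and assign the pieces to distinct leaves of $Z$. Let $H$ be the graph with vertex set $V\times V(Z)$ and the following edges.
\begin{itemize}
\item For each $x\in V$ and $yz\in E(Z)$, there is a \emph{tree edge} joining $(x,y)$ and $(x,z)$.
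\item For each piece $s$, assigned to a leaf $z$, and each $x$ in its domain with $s(x)\neq x$, there is a \emph{leaf edge} joining $(x,z)$ and $(s(x),z)$.
\end{itemize}
Note that $d=\Theta(\log h)$ and $\log|V(H)|=\Theta(h\log h)$.

\begin{lemma}
\label{graph}
The graph $H$ has the following properties, for some constant $c_1>0$.
\begin{enumerate}
\item[(a)] Some convex drawing of $H$ is the union of three noncrossing matchings.
\item[(b)] The cycle space of $H$ is spanned by cycles of length at most $8d+4$.
\item[(c)] $\qn(H)\geq2^{c_1h/\log h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Place the blocks $V\times\{z\}$ around a circle, in depth-first preorder of $Z$. In this order no two edges of $Z$ cross. Arrange a block increasingly if $z$ has even depth, and decreasingly otherwise. Then the tree edges that come from one edge of $Z$ are pairwise nested. So a proper $3$-edge-colouring of $Z$ splits the tree edges into three noncrossing matchings.

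At a leaf $z$ with piece $s$, the leaf edges with $x<s(x)$ form a nested matching, since $s$ is strictly decreasing. So do those with $x>s(x)$. Give these two matchings the two colours that are missing at $z$. They lie within the block of $z$, which no other edge of these colours touches.

(b) The pieces of $\rho_0$ and $\rho_1$ are involutions, and together they define the Hamiltonian path $0,1,-1,2,-2,\dots$ of $\Z_N$. So their leaf edges and the tree edges form a spanning tree $H_0$ of $H$. Let $e$ be any other edge. By~\eqref{relations}, $e$ lies in a closed walk of length at most $4(2d+1)$ that uses $e$ once, and otherwise uses only edges of $H_0$ and leaf edges of earlier maps. Modulo $2$, these closed walks are linearly independent, and there is one for each edge outside $H_0$. So they span the cycle space. Each of them is a sum of cycles of length at most $8d+4$.

(c) Consider a layout of $H$ with $q$ queues. The ordered pairs of equal or adjacent vertices split into $2q+1$ rising chains. Let $z_0$ be the root of $Z$, and let $\prec$ be the order induced on $V$ by the block $V\times\{z_0\}$.

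Fix a piece $s$. For each $x$ in its domain, walk from $(x,z_0)$ down to the leaf of $s$, move to $s(x)$, and walk up to $(s(x),z_0)$. This takes $2d+1$ steps, where the middle step is stationary if $s(x)=x$. Walks for different $x$ are at different vertices at all times. So two walks that use the same chain at every step keep their relative order. Hence the pairs $(x,s(x))$ are covered by $(2q+1)^{2d+1}$ rising chains under $\prec$. By Theorem~\ref{chains}, $3(2q+1)^{2d+1}\geq2^{c_0h}$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{queue}]
Let $k:=\lfloor2^{c_1h/(24\log h)}\rfloor$. For large $h$ we have $1800k^{23}<\qn(H)$, by Lemma~\ref{graph}(c). Let $G$ be the disjoint union of
$$M:=|E(H)|\,(900k^{23})^{8d+4}+1$$
copies of $H\boxtimes K_9$. By Lemma~\ref{graph}(b) and Theorem~\ref{reduction}, $\ga(G)>k$.

By Lemma~\ref{graph}(a), $H$ has maximum degree at most $3$ and book thickness at most $3$. So $G$ has maximum degree at most $3\cdot9+8=35$. By Lemma~\ref{blowup}, with the copies placed side by side, $G$ has book thickness at most $3\cdot9+5=32$.

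Since $(900k^{23})^{8d+4}=2^{O(h)}$, both $H$ and $G$ have $2^{\Theta(h\log h)}$ vertices. Given a large $n$, we can therefore choose $h=\Theta(\log n/\log\log n)$ so that both graphs have at most $n$ vertices, and then add isolated vertices. For this choice, $h/\log h=\Theta(\log n/(\log\log n)^2)$. Thus $G$ proves Theorem~\ref{main}, and $H$ proves Theorem~\ref{queue}.
\end{proof}

\end{document}
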